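# Finite-time blow-up and non-uniqueness for three-dimensional drift-diffusion systems with reversible binary reactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drift-diffusion–Poisson systems for several charged species with reversible binary reactions are globally well posed in two dimensions. Without charges they are globally well posed in every dimension. We show that global well-posedness fails for charged species in three dimensions. We construct a system with constant coefficients, valences ±1, two diffusivities and mass-action kinetics in detailed balance, for which smooth positive data blow up in finite time. The solution then has uncountably many weak continuations. Under no-flux conditions, all of them satisfy the free energy identity. We also prove that, without reactions, radial solutions never blow up, for any valences and diffusivities.

## 1. Introduction

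### 1.1 The system

Consider finitely many species with valences $z_i$ and constant diffusivities $D_i>0$:

$$\partial_tc_i=D_i\operatorname{div}(\nabla c_i-z_ic_iE)+R_i(c),\qquad E=-\nabla V,\qquad-\Delta V=\sum_iz_ic_i-A. \tag{1}$$

The Debye length has been scaled to one. The memristor model of Jourdana, Jüngel and Zamponi [JJZ] is the case of three species with $z_i=\pm1$, $D_i\in\{1,1/\varepsilon\}$ and $R=0$.

A *reversible binary network* is a finite list of reactions $a+b\rightleftharpoons a'+b'$ with $z_a=z_{a'}$ and $z_b=z_{b'}$. Thus two particles collide and change only their internal states. The kinetics is of mass-action type:

$$R(c)=\sum_{\text{reactions}}(k^+c_ac_b-k^-c_{a'}c_{b'})(\mathbf e_{a'}+\mathbf e_{b'}-\mathbf e_a-\mathbf e_b).$$

Each reaction has its own constants $k^\pm>0$. We require detailed balance: there are $\gamma_i>0$ such that $k^+\gamma_a\gamma_b=k^-\gamma_{a'}\gamma_{b'}$ for every reaction.

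Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain with $\partial\Omega=\Gamma_D\cup\Gamma_N$, where $\Gamma_D$ is closed and has positive measure. Fix time-independent data $A\in L^\infty(\Omega)$, $\bar V\in W^{1,\infty}(\Omega)$, and $\bar c_i$ smooth and positive on $\overline\Omega$. We impose $V=\bar V$ on $\Gamma_D$ and $\partial_\nu V=0$ on $\Gamma_N$. Each species is either *blocked* (zero flux on $\partial\Omega$) or *Ohmic* ($c_i=\bar c_i$ on $\Gamma_D$, zero flux on $\Gamma_N$).

We assume that, for some $q>3$, the solution of $-\Delta V=f$ with these boundary conditions satisfies

$$\|\nabla V\|_{L^q}\le C(1+\|f\|_{L^\infty}). \tag{E}$$

This holds if $\Gamma_D=\partial\Omega$ [JK], and for many device geometries [DKR]. Under (E), bounded weak solutions are unique, by the usual $L^2$ estimate.

If all species are blocked, the free energy

$$\mathcal F=\int_\Omega\sum_i\Big(c_i\log\frac{c_i}{\gamma_i}-c_i+z_ic_i\bar V\Big)+\frac12|\nabla(V-\bar V)|^2$$

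of a solution bounded above and away from zero satisfies

$$-\frac{d\mathcal F}{dt}=\int_\Omega\sum_iD_ic_i|\nabla(\log c_i+z_iV)|^2+\sum_{\text{reactions}}(k^+c_ac_b-k^-c_{a'}c_{b'})\log\frac{k^+c_ac_b}{k^-c_{a'}c_{b'}}. \tag{2}$$

### 1.2 Previous results

*Two dimensions.* Gajewski–Gröger [GG] and Glitzky–Hünlich [GH] developed a global theory of unique bounded solutions for any number of species, which admits binary reactions. For the memristor model, boundedness is proved in [JJZ], and uniqueness and long-time behaviour in [JN].

*No charges.* Quadratic reaction-diffusion systems with mass control have global classical solutions in every dimension [CGV, S, FMT]. The blow-up examples of Pierre and Schmitt [PS] lie outside this class.

*Three dimensions.* Global weak solutions were constructed in [BFPR] for bounded reaction terms and in [JJZ] for the memristor model. The paper [BFPR] lists their uniqueness as open. Bounded solutions are known under additional assumptions, such as:

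- two species, or equal diffusivities and equal $|z_i|$ [CIL, L];
- small data [AG];
- degenerate diffusion or Fermi–Dirac statistics [JV, HJP].

See also the review [J]. The preprint [X] claims large-data regularity for a reaction-free system on the whole space; we have not checked it and do not use it. To our knowledge, no example of blow-up or non-uniqueness was known for a system (1) with detailed balance.

### 1.3 Results

**Theorem 1.** For every sufficiently small $\varepsilon>0$ there is a reversible binary network, with $z_i=\pm1$ and $D_i\in\{1,1/\varepsilon\}$, having the following property. Take any domain, data and boundary conditions as in §1.1, and any ball $B\subset\Omega$ with centre $x_0$. Then there are $T>0$ and smooth positive initial data $c^0$, equal to $\bar c$ outside $B$, such that:

**(a) Blow-up.** The unique locally bounded solution exists on $[0,T)$ and satisfies, for all $i$,

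$$\frac{C^{-1}}{|x-x_0|^2+|t-T|}\le c_i(x,t)\le\frac{C}{|x-x_0|^2+|t-T|}. \tag{3}$$

**(b) Non-uniqueness.** There are uncountably many weak solutions on $[0,2T]$ with initial data $c^0$. Each satisfies (3), and

$$c\in C([0,2T];L^p)\ \text{ for }p<\tfrac32,\qquad\sqrt{c_i}\in L^2(0,2T;H^1),\qquad R(c)\in L^1.$$

If all species are blocked, each satisfies the integrated form of (2) between any two times.

The data can be chosen so that $c^0\to\bar c$ in $L^p$, $p<3/2$, as $B$ shrinks.

So the restriction to two dimensions in the general multi-species theory cannot be removed. The singularity is interior and asymptotically radial. The next theorem shows that radial blow-up requires reactions. It applies in particular to the model of [JJZ], for every $\varepsilon$.

**Theorem 2.** Let $R=0$, with any number of species, any real $z_i$ and any $D_i>0$. Let $\Omega$ be the unit ball of $\mathbb R^3$ and $\Gamma_D=\partial\Omega$. Let $\bar V,\bar c_i$ be constant and $A$ smooth and radial. Then all bounded, nonnegative, radial initial data generate a global solution, bounded on every finite time interval.

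The network in Theorem 1 is large and is constructed for the purpose. We do not decide whether non-radial solutions of the reaction-free model can blow up.

**Method.** Regard the ions of one sign as a mixture of slow and fast states. If the composition varies suitably, the field pumps both signs inward (§2). The main step is to realize this variation exactly by mass-action kinetics, with internal energy paying for the lost entropy (§3). We then make the solution unstable after the blow-up time (§4) and place it in $\Omega$ (§5).

Fitting a nonlinearity to a prescribed self-similar solution goes back to [PS]. Non-uniqueness from an unstable self-similar solution follows Jia–Šverák [JS] and Albritton–Brué–Colombo [ABC], who also use inner–outer gluing. The instability comes from a variant of the majority rule of [AAE]. Proposition 8 uses Kondrat'ev's Mellin transform method.

## 2. A self-similar solution of the conservation laws

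In §§2–4 we work on $\mathbb R^3\times\mathbb R$ with $A=0$, and the singularity is at the origin. Put

$$y=|x|^2,\qquad(t,y)=s(\cos\vartheta,\sin\vartheta).$$

We let $\vartheta$ range over the whole circle, although only $[0,\pi]$ is physical. Let $\mathcal H_k^\infty$ be the space of functions $f(y,t)=s^{-k}P(\vartheta)$ with $P$ smooth. Let $\mathcal H_k$ be the subspace where $P$ is a trigonometric polynomial. We call $P$ the *profile* and denote it by $f$ as well. The operators $\partial_t,\partial_y$ map $\mathcal H_k$ to $\mathcal H_{k+1}$, and multiplication by $y$ maps $\mathcal H_{k+1}$ to $\mathcal H_k$.

We have $\operatorname{div}(xf)=\mathcal Df:=3f+2yf_y$. For a field $E=x\,h(y,t)$, put

$$L_\pm g:=\operatorname{div}(\nabla g\mp gE)=\mathcal D(2g_y\mp hg).$$

**Integration rule.** Suppose $f\in\mathcal H_2^\infty$ and $\int_{\mathbb R}f(y,\pm1)\,dy=0$. Then $\partial_yg=f$ has a unique solution in $\mathcal H^\infty_1$, with profile $(\cos\vartheta)^{-1}\int_{\pi/2}^\vartheta f$. Indeed, the two conditions say that this primitive is periodic and vanishes at the zeros of $\cos\vartheta$. The solution depends continuously on $f$ in $C^\infty$, and lies in $\mathcal H_1$ if $f\in\mathcal H_2$. The same rule holds with $y$ and $t$ exchanged.

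**Lemma 3.** There are $m_\pm,g_\pm\in\mathcal H_1$ such that

$$\partial_tm_\pm=2\partial_yg_\pm\mp hg_\pm,\qquad h=m_+-m_-, \tag{4}$$

and $g_\pm>0$, $\mathcal Dm_\pm>0$ on $[0,\pi]$.

*Proof. Step 1: a smooth solution for $y\ge0$.* Choose $\varphi\in C_c^\infty((1,\infty))$ taking both signs, and $\beta>0$. Put $\phi=\beta\varphi(-y/t)$ for $t<0$, $\phi=0$ for $t\ge0$, and $h=-2\phi_y$. For $m$ smooth and homogeneous of degree $-1$, define

$$g_\pm[m]=-\tfrac12e^{\mp\phi}\int_y^\infty e^{\pm\phi}\,\partial_tm\;dy'.$$

This function is homogeneous of degree $-1$ and smooth on $\{y\ge0\}\setminus\{0\}$. It solves $\partial_tm=2\partial_yg\mp hg$.

Take $m_0=((t+y)^2+y^2)^{-1/2}$. Then

$$\mathcal Dm_0=(3t^2+4ty+2y^2)m_0^3>0,\qquad-\partial_tm_0=(t+y)m_0^3 .$$

Hence $g_\pm[m_0]>0$ where $t+y\ge0$. By homogeneity it remains to consider $t=-1$ and $0\le y<1$. There

$$2g_\pm[m_0]\ge-\int_0^1m_0^3\,dy'+\int_1^\infty e^{\pm\beta\varphi}(y'-1)m_0^3\,dy',$$

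which is positive for both signs when $\beta$ is large. Fix such a $\beta$. Then $m_-=\Lambda m_0$, $m_+=\Lambda m_0+h$ and $g_\pm=g_\pm[m_\pm]$ solve (4). They satisfy the positivity conditions for large $\Lambda$.

*Step 2: polynomial profiles.* Put $m=m_++m_-$, $g=g_++g_-$ and $\tilde g=g_+-g_-$. Then (4) reads

$$2\tilde g_y=h_t+hg,\qquad m_t=2g_y-h\tilde g .$$

By the integration rule, a pair $h,g\in\mathcal H_1^\infty$ determines a solution provided that

$$\int_{\mathbb R}(h_t+hg)(y,\pm1)\,dy=0,\qquad\int_{\mathbb R}(2g_y-h\tilde g)(\pm1,t)\,dt=0. \tag{5}$$

To define $\tilde g$ for every pair, first subtract from $h_t+hg$ the combination of $s^{-2}$ and $s^{-2}\cos\vartheta$ that cancels the first two integrals. The four integrals in (5) then form a continuous map $\Psi(h,g)\in\mathbb R^4$, affine in $g$.

Let $\psi\in\mathcal H_1^\infty$ have a bump profile, supported in a short arc of an open quadrant on which $h\ne0$. We use two variations of $g$.

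1. Adding $\psi$ changes exactly one of the first two integrals.
2. Adding $\dot g=2\psi_y/h$ leaves the first two unchanged and adds $\psi$ to $\tilde g$. Euler's relation gives $y\dot g_y=-\partial_t(t\dot g)$. So exactly one of the last two integrals changes, by $-\int h\psi\,dt\ne0$.

Extend $h,g$ from Step 1 smoothly to the circle, with $h\not\equiv0$ in both quadrants of $\{y<0\}$. Variations supported in $\{y<0\}$ achieve the three conditions at $t=\pm1$ and $y=-1$. On $\{y\ge0\}$ the resulting $\tilde g$ is that of Step 1, since both equal $-\frac12\int_y^\infty(h_t+hg)$. Hence the condition at $y=1$ also holds, and $m$ is unchanged on $\{y\ge0\}$.

Now $\Psi(h,g)=0$, and four of the variations above have independent images in $\mathbb R^4$. Approximate $h$, $g$ and these four variations in $C^\infty$ by elements of $\mathcal H_1$. Solving an invertible $4\times4$ linear system restores $\Psi=0$, with a correction tending to zero. This gives solutions of (4) in $\mathcal H_1$ that converge to the smooth one. Positivity on $[0,\pi]$ persists. ∎

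Fix this solution and put $E^*=xh$. The densities $n_\pm=\mathcal Dm_\pm$ satisfy

$$\partial_tn_\pm=L_\pm g_\pm,\qquad\operatorname{div}E^*=n_+-n_- .$$

**Lemma 4.** There are $u,v\in\mathcal H_1$ such that $G:=L_-v-\partial_tu$ is positive on $[0,\pi]$.

*Proof.* For $w\in\mathcal H_2^\infty$, Euler's relation gives $\mathcal Dw=w-2\partial_t(tw)$. For $v\in\mathcal H_1^\infty$ it gives $yv_y=-\partial_t(tv)$. Hence, in terms of profiles,

$$\int_{\mathbb R}L_-v(1,t)\,dt=-2v(0)-2v(\pi)+\int_0^\pi hv\,d\vartheta .$$

Choose $|v|\le1$ with $v(0)=-1$, supported close to $\vartheta=0$. The right side is then a positive number $\pi\kappa$. Since $\int s^{-2}dt=\pi$ at $y=1$, the function $u=\int_{-\infty}^t(L_-v-\kappa s^{-2})\,dt'$ has a smooth profile on $[0,\pi]$, as in the integration rule. Thus $L_-v-u_t=\kappa s^{-2}$. Now approximate $u,v$ in $C^2([0,\pi])$ by trigonometric polynomials. ∎

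Multiply $u,v,G$ by a small constant, so that the three pairs

$$(n_+,g_+),\qquad\tfrac12(n_-,g_-)+(u,v),\qquad\tfrac12(n_-,g_-)-(u,v)$$

are positive on $[0,\pi]$. Call them *cations*, *fuel* and *waste*, with valences $+1,-1,-1$.

Fix $d_1>0$ small and put $d_2=d_1/\varepsilon$. For all small $\varepsilon$, each pair $(n,g)$ satisfies $d_1n<g<d_2n$ on $[0,\pi]$. It therefore splits as

$$n=c'+c'',\qquad g=d_1c'+d_2c'',$$

with $c',c''\in\mathcal H_1$ positive on $[0,\pi]$. This gives six *bulk species*, each slow (diffusivity $d_1$) or fast (diffusivity $d_2$). A final rescaling of time turns $d_1,d_2$ into $1,1/\varepsilon$.

The *residual* of a species is $r_i=\partial_tc_i-D_iL_{z_i}c_i\in\mathcal H_2$. The residuals sum to $0$ over the cations, to $-G$ over the fuel, and to $G$ over the waste. We must now produce the residuals by reactions.

## 3. Realization by a reaction network

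**Proposition 5.** There are a reversible binary network with $z_i=\pm1$, $D_i\in\{d_1,d_2\}$, and functions $c_i\in\mathcal H_1$, positive on $[0,\pi]$, such that $(c,E^*)$ solves (1) on $\mathbb R^4\setminus\{0\}$.

The proof is finite-dimensional convex geometry. Throughout this section we work with profiles.

### 3.1 A finite family of catalysts

Choose $0<\vartheta_1<\pi/2$ so that $G$ and the six bulk profiles are positive on $J=[-\vartheta_1,\pi+\vartheta_1]$. Put

$$Z_0=\sin\vartheta+\sin\vartheta_1,\qquad Z=Z_0(1+aZ_0+a^2Z_0^2).$$

Then $Z>0$ in the interior of $J$ and $Z<0$ outside $J$. At the endpoints of $J$ we have $Z'=Z_0'\ne0$ and $Z''=Z_0''+2a(Z_0')^2$.

The coefficient of $Z''$ in $r_Z^\pm:=(\partial_t-d_1L_\pm)Z$ is $-4d_1\sin\vartheta\cos^2\vartheta$, which is positive at both endpoints. Fix $a$ so large that $r_Z^\pm>0$ there. Then, for large $b$,

$$Y_\pm:=r_Z^\pm+bZ^2>0\quad\text{on the whole circle.} \tag{6}$$

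Let $\mathcal S_0$ consist of $1$, $G$, $Y_\pm$ and the six bulk profiles. Let $\mathcal V$ and $\mathcal W$ be the real trigonometric polynomials of degree at most $N$ and $2N$. Take $N\ge\deg h+3$ so large that $\mathcal S_0\cup\{Z\}\subset\mathcal V$. Products of elements of $\mathcal V$ span $\mathcal W$, and residuals of elements of $\mathcal V$ lie in $\mathcal W$.

Let $\mathcal B\subset\mathcal V$ be a union of closed Euclidean balls centred at the points of $\mathcal S_0$, so small that all its elements are positive on $J$.

**Lemma 6.** There is a finite set $\mathcal S$, with $\mathcal S_0\cup\{Z\}\subset\mathcal S\subset\mathcal B\cup\{Z\}$, such that the convex cones $\mathcal C=\operatorname{cone}\mathcal S\subset\mathcal V$ and $\mathcal P=\operatorname{cone}\{UU':U,U'\in\mathcal S\}\subset\mathcal W$ satisfy:

1. $\mathcal S_0\subset\operatorname{int}\mathcal C$;
2. $X\mathcal V+\mathcal P=\mathcal W$ for every $X\in\mathcal B$;
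3. $G,Y_\pm\in\operatorname{int}\mathcal P$.

*Proof.* Take an increasing sequence of finite sets containing $\mathcal S_0\cup\{Z\}$, with union dense in $\mathcal B\cup\{Z\}$. Property 1 holds for all late members.

Suppose property 2 fails for every member. A proper convex cone lies in a half-space. By compactness we obtain $X\in\mathcal B$ and $0\ne\lambda\in\mathcal W^*$ with

$$\lambda(X\mathcal V)=0,\qquad\lambda(UU')\ge0\quad\text{for all }U,U'\in\mathcal B\cup\{Z\}.$$

The point $X$ lies in a ball $\mathcal B'\subset\mathcal B$. The nonzero symmetric form $\lambda(UU')$ is nonnegative for $U,U'\in\mathcal B'-X$. The closed cone generated by $\mathcal B'-X$ contains a half-space $\mathbb H$, so the form is nonnegative on $\mathbb H\times\mathbb H$. It therefore vanishes on $\partial\mathbb H\times\mathcal V$. Thus $\lambda(UU')=\ell(U)\ell(U')$ for a real functional $\ell\ne0$.

Put $a_j=\ell(e^{\mathrm ij\vartheta})$ for $|j|\le N$. The product $a_ja_k$ depends only on $j+k$, and $a_{-j}=\bar a_j$. Hence $|a_j|=|a_0|\ne0$ and $a_0a_{j+1}=a_1a_j$. It follows that $\ell(U)=a_0U(\vartheta_0)$ for some real $\vartheta_0$.

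Now $X(\vartheta_0)=0$, so $\vartheta_0\notin J$. But then $\lambda(Z\cdot1)=a_0^2Z(\vartheta_0)<0$, a contradiction. So properties 1 and 2 hold for all late members.

For property 3, let $\lambda\ge0$ on $\mathcal P$ with $\lambda(G\cdot1)=0$. Since $G\in\operatorname{int}\mathcal C$, we get $\lambda(U\cdot1)=0$ for all $U\in\mathcal V$. Since $1\in\operatorname{int}\mathcal C$, we then get $\lambda(U\mathcal V)=0$ for all $U\in\mathcal C$. So $\lambda=0$, and $G$ is interior. The same argument applies to $Y_\pm$. ∎

By (6) and property 3,

$$r_Z^\pm\in Z\mathcal V+\operatorname{int}\mathcal P. \tag{7}$$

**Lemma 7.** Let $(X_i)_{i\in I}$ be a finite family in $\mathcal C$ containing every element of $\mathcal S$. Suppose $X_{i_Z}=Z$ and all other members lie in $\mathcal B$. Then the vectors

$$X_iU(\mathbf e_j-\mathbf e_i),\qquad i\ne j,\quad U\in\mathcal S,$$

span $\{f\in\mathcal W^I:\sum f_i=0\}$. Every $f$ in this space with $f_{i_Z}\in Z\mathcal V+\operatorname{int}\mathcal P$ is a combination of these vectors with all coefficients strictly positive.

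*Proof.* Let $\mathcal K$ be the cone they generate, and choose $o\in I$ with $X_o=1$. If $v\in\mathcal V$, then $a-v\in\mathcal C$ for a large constant $a$. Hence

$$X_iv(\mathbf e_i-\mathbf e_o)=aX_oX_i(\mathbf e_i-\mathbf e_o)+X_i(a-v)(\mathbf e_o-\mathbf e_i)\in\mathcal K .$$

Consequently, for $U\in\mathcal S$,

$$X_jU(\mathbf e_i-\mathbf e_o)=X_jU(\mathbf e_i-\mathbf e_j)+X_jU(\mathbf e_j-\mathbf e_o)\in\mathcal K.$$

So $(X_i\mathcal V+\mathcal P)(\mathbf e_i-\mathbf e_o)\subset\mathcal K$ for all $i$.

Writing $f=\sum f_i(\mathbf e_i-\mathbf e_o)$ and using Lemma 6, we see that $\mathcal K$ contains every $f$ in the statement. These form a nonempty relatively open set, which proves the spanning claim. To make all coefficients positive, first subtract from $f$ a small multiple of the sum of all generators. ∎

### 3.2 Proof of Proposition 5

**Species.** Let $K\ge2$. We use one group $I_+$ of valence $+1$ and groups $I_0,\dots,I_K$ of valence $-1$. The index $k$ of $I_k$ will be an energy level. Put the two cations in $I_+$, the two fuel species in $I_K$, and the two waste species in $I_0$.

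To each group add one slow species for each $U\in\mathcal S$. In $I_k$ it is called $(U,k)$. Its profile is $\theta U$ in the groups $I_+,I_0,I_K$, and $\theta U/(K-1)$ in the others. Its *shape* is $X_i=U$.

To compensate, subtract $\theta\sum_{\mathcal S}U$ from the slow cation and from the slow fuel, and subtract $2\theta\sum_{\mathcal S}U$ from the slow waste. The shape of a bulk species is its modified profile. The Poisson equation and the total $\sum_ic_i$ are unchanged.

Fix $\theta>0$, independently of $K$, so small that the bulk shapes lie in $\mathcal B\cap\mathcal C$ and

$$G_1:=G-\theta(\partial_t-d_1L_-)\sum_{\mathcal S}U\in\operatorname{int}\mathcal P .$$

The residuals now sum to $0$ on $I_+$, to $-G$ on $I_K$, to $G_1$ on $I_0$, and to $(G-G_1)/(K-1)$ on each intermediate group.

**Splitting the residual.** Since $G,G_1\in\operatorname{int}\mathcal P$, we can write

$$G=\sum_{U\in\mathcal S}UW_{U,K},\qquad G_1=\sum_{U\in\mathcal S}UW_{U,1},\qquad W_{U,K},W_{U,1}\in\operatorname{int}\mathcal C .$$

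Define $W_{U,k}$ by affine interpolation in $k$, and define $f$ by

$$r=f+\sum_{k=1}^K\sum_{U\in\mathcal S}UW_{U,k}\,(\mathbf e_{(U,k-1)}-\mathbf e_{(U,k)}). \tag{8}$$

Then $f$ sums to zero on each group. By (7), its components of shape $Z$ lie in $Z\mathcal V+\operatorname{int}\mathcal P$. On $I_+,I_0,I_K$ it does not depend on $K$. On each intermediate group it is $1/(K-1)$ times one fixed vector.

Apply Lemma 7 to these four fixed vectors. We obtain

$$f=\sum p_{ijU}X_iU(\mathbf e_j-\mathbf e_i),\qquad p_{ijU}>0,$$

where $i\ne j$ range over pairs in the same group. Moreover $P_U:=\sum_{i,j}p_{ijU}X_i$ does not depend on $K$.

**Forward reactions.** For $i,j$ in the same group (possibly equal), $U\in\mathcal S$ and $1\le k\le K$, introduce the reaction

$$i+(U,k)\longrightarrow j+(U,k-1). \tag{9}$$

For $i\ne j$, give it the flux $K^{-1}p_{ijU}X_iU$.

The $W_{U,k}$ lie in a compact subset of $\operatorname{int}\mathcal C$ that does not depend on $K$. So there is $\kappa>0$ such that, for all large $K$,

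$$W_{U,k}-K^{-1}P_U-\kappa\sum_ic_i\in\mathcal C .$$

Hence $W_{U,k}-K^{-1}P_U=\sum_i\kappa_{iUk}c_i$ with constants $\kappa_{iUk}\ge\kappa$. Give the reaction (9) with $j=i$ the flux $\kappa_{iUk}c_iU$.

Each flux is a positive constant times the product of the two reactant concentrations. The total flux for given $(U,k)$ is $UW_{U,k}$. By (8), these irreversible mass-action reactions produce exactly $r$. Taking $U=1$, we also record that on the physical region

$$\text{the reactions having }i\text{ as a product have total flux at least }K\kappa\,c_i/s. \tag{10}$$

**Reverse reactions.** Consider the vectors $c_ac_b(\mathbf e_{a'}+\mathbf e_{b'}-\mathbf e_a-\mathbf e_b)$ of the reactions (9). They span

$$\mathcal Z=\Big\{(f_i):f_i\in\mathcal W,\ \sum_{z_i=1}f_i=\sum_{z_i=-1}f_i=0\Big\}.$$

Indeed, subtracting the vector with $j=i$ gives the vectors of Lemma 7, which span everything with zero sum on each group. Modulo these, the vectors with $j=i$ transfer any element of $\mathcal W$ between adjacent levels.

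Replace $c_ac_b$ by $c_ac_b-\delta c_{a'}c_{b'}$ in each reaction. The linear map from rate constants to $\mathcal Z$ depends continuously on $\delta$ and is onto at $\delta=0$. So, for small $\delta>0$, the residual $r$ is still produced by positive rate constants, and these converge to the original ones as $\delta\to0$.

Detailed balance holds with $\gamma_i=\delta^k$ on $I_k$ and $\gamma_i=1$ on $I_+$. ∎

### 3.3 Labels

Replace each species $i$ by three copies $(i,\sigma)$, $\sigma\in\{-1,0,1\}$, with the same $z_i,D_i,\gamma_i$. Replace each reaction by the nine reactions

$$(a,\sigma)+(b,\sigma')\rightleftharpoons(a',\sigma'')+(b',\sigma''),\qquad\sigma''=\operatorname{sgn}(\sigma+\sigma'),$$

with the same rate constants. Detailed balance is preserved. Each value of $\sigma''$ arises from exactly three pairs, so

$$c^*_{(i,\sigma)}=c_i/3$$

solves the new system. This is the network of Theorem 1. The constants $K$ and $\delta$ are fixed in Proposition 9.

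## 4. The linearized problem

Put $\varrho=(|x|^4+t^2)^{1/4}$. Then $c^*_i\asymp\varrho^{-2}$ and $|E^*|\le C\varrho^{-1}$.

Let $\mathsf H=\operatorname{diag}(\partial_t-D_i\Delta)$. A *source* is a pair $F=(f,g)$, standing for $f+\operatorname{div}g$. Write $|F|_*=\varrho^4|f|+\varrho^3|g|$. Define

$$\mathcal E[u]=\frac{x}{4\pi|x|^3}*\sum_iz_iu_i,\qquad N_0(c)=\big(R(c),\,(-D_iz_ic_i\mathcal E[c])_i\big),\qquad\mathcal L=N_0'(c^*).$$

By Gauss's law, $\mathcal E[c^*]=E^*$. Space-time has parabolic dimension five, so $\mathsf Hc^*=N_0(c^*)$ holds in distributions across the origin. Let $\mathcal GF$ be the Duhamel integral for $\mathsf H$ from $t=-\infty$, and put $\mathcal M=\mathcal G\mathcal L$.

We use two kinds of weight: $\omega=1$, and $\omega=t_+^\mu$ with $\mu>0$. For $|\alpha|<1$, let $X^\omega_\alpha$ be the space of functions $u=\omega\varrho^{\alpha-2}\tilde u$, normed by $\sup|\tilde u|$. Here $\tilde u$ is bounded and continuous on $\mathbb R^4\setminus\{0\}$ in the first case, and on $\{t\ge0\}\setminus\{0\}$ in the second. Let $Y_\alpha^\omega$ be the space of measurable sources with $|F|_*\le C\omega\varrho^\alpha$, normed by the best constant.

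For $u\in X^\omega_\alpha$, direct integration gives $|\mathcal E[u]|\le C\omega\varrho^{\alpha-1}\|u\|$. So $\mathcal L:X_\alpha^\omega\to Y^\omega_\alpha$ is bounded. The heat kernel and its gradient are $O(\varrho^{-3})$ and $O(\varrho^{-4})$, and $\omega$ is nondecreasing. Hence $|\mathcal GF|\le C\omega\varrho^{\alpha-2}\|F\|$. Moreover,

$$\|\omega^{-1}\mathcal GF\|_{C^{1/4}(\{1/2\le\varrho\le2\})}\le C\|F\|_{Y^\omega_\alpha}. \tag{11}$$

For $\omega=1$ this is the interior Hölder estimate. For $\omega=t_+^\mu$, that estimate bounds the Hölder norm of $\mathcal GF$ up to time $t$ by $Ct^\mu\|F\|$. The Gaussian bounds also give $|\mathcal GF|\le Ct^{\mu+1/2}\|F\|$ on the shell. Together these imply (11). Thus $\mathcal G:Y^\omega_\alpha\to X^\omega_\alpha$ is bounded.

**Proposition 8.** Fix $\omega$. For all $\alpha\in(0,1)$ outside a countable set, $I-\mathcal M$ has a bounded right inverse on $X^\omega_\alpha$. Hence there is a bounded map $\mathcal R^\omega:Y_\alpha^\omega\to X_\alpha^\omega$ such that $u=\mathcal R^\omega F$ solves $\mathsf Hu=\mathcal Lu+F$.

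*Proof.* Let $\Sigma$ be the sphere $\{\varrho=1\}$, or its half $\{t\ge0\}$ if $\omega=t_+^\mu$. Extend vector-valued functions $\varphi\in C(\Sigma)$ to be invariant under parabolic dilations. Since $\mathcal M$ commutes with dilations, for $|\operatorname{Re}\zeta|<1$ we have

$$\mathcal M(\omega\varrho^{\zeta-2}\varphi)=\omega\varrho^{\zeta-2}M(\zeta)\varphi .$$

The operators $M(\zeta)$ on $C(\Sigma)$ depend holomorphically on $\zeta$, and they are compact by (11).

Dilation by $\exp(\pi/|\operatorname{Im}\zeta|)$ multiplies $\varrho^{\zeta-2}$ by a negative number. Comparing a point of $\Sigma$ with its dilate in (11) gives

$$\|M(\zeta)\|\le C|\operatorname{Im}\zeta|^{-1/4}$$

for large $|\operatorname{Im}\zeta|$, locally uniformly in $\operatorname{Re}\zeta$. By the analytic Fredholm theorem, $I-M(\zeta)$ is invertible except at finitely many points in each closed substrip.

Suppose $\alpha$ is not the real part of an exceptional point. Then $M^5(I-M)^{-1}$ is holomorphic and $O(|\operatorname{Im}\zeta|^{-5/4})$ in a strip around $\operatorname{Re}\zeta=\alpha$. By shifting the contour, its restriction to that line is the Fourier transform of a continuous, exponentially decaying, operator-valued kernel $S$.

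Identify $X^\omega_\alpha$ with $C_b(\mathbb R;C(\Sigma))$ through the variable $\log\varrho$. The bounded operator

$$I+\mathcal M+\dots+\mathcal M^4+S*$$

is a right inverse of $I-\mathcal M$ on the functions $\varrho^{\mathrm i\xi}\varphi$, $\xi\in\mathbb R$. Every element of $C_b(\mathbb R;C(\Sigma))$ is a bounded, locally uniform limit of finite sums of such functions. Both $\mathcal M$ and $S*$ respect these limits, by dominated convergence and (11). So the identity holds on the whole space. Finally, take real parts. ∎

**Proposition 9.** If $K$ is large and then $\delta>0$ is small, there are $\mu>0$ and a real solution $u_0$ of $\mathsf Hu_0=\mathcal Lu_0$ on $\mathbb R^4$ such that

$$|u_0|\le Ct_+^\mu\varrho^{-2},\qquad\limsup_{\varrho\to0,\ t>0}t^{-\mu}\varrho^2|u_0|>0 .$$

*Proof.* The network is symmetric under $\sigma\mapsto-\sigma$, so $\mathcal L$ preserves the odd vectors $u_{(i,\sigma)}=\sigma u_i$. These carry no charge. They therefore satisfy a local parabolic system, with drift $O(\varrho^{-1})$ and zero-order coefficients $O(\varrho^{-2})$.

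On the space of continuous odd vectors with norm $\sup(1+|x|^2)|u|$, define

$$\mathsf T_\delta:\ u(\cdot,1)\longmapsto4u(2\,\cdot,4).$$

The corresponding map for $\mathsf Hu=0$ is power-bounded. The difference between the two maps is a Duhamel term, which is Hölder continuous and $O(|x|^{-3})$. That difference is therefore compact. So the spectrum of $\mathsf T_\delta$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

Take $\delta=0$ and write $u_i=c_i\xi_i/3$. Consider an unlabelled reaction with reactants $a,b$ and flux $\Phi$. The flux of its copy $(\sigma,\sigma')$ varies by $\Phi(\sigma\xi_a+\sigma'\xi_b)/9$. Summing over labels and using the equation for $c_i$ gives

$$c_i\big(\partial_t\xi_i-D_i\Delta\xi_i+\mathbf b_i\cdot\nabla\xi_i\big)=\sum\Phi\Big(\frac23\xi_a+\frac23\xi_b-\xi_i\Big). \tag{12}$$

The sum runs over the occurrences of $i$ as a product. The drift $\mathbf b_i=D_i(z_iE^*-2\nabla\log c_i)$ depends only on the shape, valence and diffusivity. So $|\mathbf b_i|\le C/\varrho$ with $C$ independent of $K$. The system (12) is cooperative.

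Insert $\xi_i=tp^2$ for all $i$, where $p=(1-|x|^2/t)_+$. On $\{p>0\}$, the left side of (12) divided by $c_i$ is at most

$$C_1p-8D_i\le C_2p^2,$$

with constants independent of $K$. By (10), the right side divided by $c_i$ is at least $K\kappa p^2/(3\sqrt2)$. For large $K$ we thus have a subsolution.

By comparison, the solution with the same data at $t=1$ satisfies $\xi_i(0,t)\ge t$. So $\mathsf T_0$ has spectral radius at least $4$, and hence an isolated eigenvalue of modulus at least $4$.

Since $\mathsf T_\delta\to\mathsf T_0$ in norm, for small $\delta>0$ there is an eigenvalue $\lambda$ with $|\lambda|=4^\mu>1$. The corresponding solution obeys $4u(2x,4t)=\lambda u(x,t)$. Extend it to all $t>0$ by this relation, and by zero to $t\le0$. The extension satisfies $|u|\le Ct_+^\mu\varrho^{-2}$, so it solves the equation across $t=0$. Its real or imaginary part has both required properties. ∎

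## 5. Proof of Theorem 1

Fix $0<\alpha\le\min(1/2,2\mu)$ such that Proposition 8 holds for both weights $1$ and $t_+^\mu$. Translate so that $x_0=0$ and the time interval is $[-T,T]$.

Choose $B_{2r}\Subset B$ and a smooth cutoff $0\le\chi\le1$, supported in $B_{2r}$ and equal to $1$ on $B_r$. Put $Q=B_\eta\times(-T,T)$, where $\eta<\min(r,1)/2$ and $T\le\eta^2$ will be chosen below.

We use the standard De Giorgi estimate [LSU, Ch. III, §7]. Let $w$ solve $\mathsf Hw=O$ weakly in $\Omega\times(-T,T)$, with zero initial data. Assume $w_i=0$ on $\Gamma_D$ for Ohmic species, and the natural boundary condition otherwise. Since $q>3$, there is $\kappa_0>0$ such that

$$\|w(t)\|_{L^\infty}\le CT^{\kappa_0}\sup_{t'\le t}\|O(t')\|_{L^q}. \tag{13}$$

The proof uses only truncations and the Sobolev inequality, so it covers these boundary conditions.

**Step 1: the ansatz.** We seek

$$c=\chi v+(1-\chi)\bar c+w,\qquad v=c^*+u .$$

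Let $E[c]$ be the field given by the Poisson problem in $\Omega$. Put $N(c)=(R(c),(-D_iz_ic_iE[c])_i)$. We must solve $\mathsf Hc=N(c)$ weakly. Define

$$F(u,w)=\mathbf 1_Q\big[N(c)-N_0(c^*)-\mathcal Lu\big],\qquad(f,g)=N_0(c^*)+\mathcal Lu+F(u,w),$$

and, with $D=\operatorname{diag}(D_i)$,

$$O(u,w)=N(c)-\big(\chi f-g\cdot\nabla\chi+Dv\Delta\chi,\ \chi g-2Dv\nabla\chi\big)+\big(0,\,D\nabla((1-\chi)\bar c)\big).$$

If $\mathsf Hv=(f,g)$, the middle bracket equals $\mathsf H(\chi v)$. Therefore $c$ solves (1), with its boundary conditions, whenever

$$\mathsf Hu=\mathcal Lu+F(u,w)\ \text{ on }\mathbb R^4,\qquad\mathsf Hw=O(u,w)\ \text{ as in (13)}. \tag{14}$$

Note that $O(u,w)$ vanishes on $Q$.

**Step 2: estimates at fixed time.** For $\beta\in\{0,\alpha\}$, put

$$[u,w]_\beta(t)=\sup_x\varrho^{2-\beta}|u(x,t)|+\|w(t)\|_{L^\infty}.$$

We consider pairs with $[u,w]_\alpha\le2\nu$ on $[-T,T]$. Here $\nu>0$, independent of $\eta$ and $T$, is so small that

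$$\tfrac12\le\frac{c_i}{\chi c_i^*+(1-\chi)\bar c_i}\le\tfrac32 . \tag{15}$$

Let $V_0$ be the Newton potential of $\chi\sum z_iv_i$. Then $V-\chi V_0$ satisfies the boundary conditions for $V$ and has a bounded Laplacian. Also $\mathcal E[(1-\chi)v]$ is bounded on $B_{r/2}$. By (E) and interior estimates,

- $E':=E[c]-\mathcal E[v]$ is bounded in $L^\infty(B_{r/2})$;
- $E[c]$ is bounded in $L^q(\Omega\setminus B_\eta)$ by a constant $C_\eta$.

Both are affine in $(u,w)$, and the same argument bounds their linear parts in terms of $[u,w]_\beta$.

On $Q$, the two components of $F$ are

$$R'(c^*)w+R(u+w),\qquad-D_iz_i\big(c_iE'+w_iE^*+(u_i+w_i)\mathcal E[u]\big).$$

Recall that $R$ is quadratic and $\alpha+\beta\le1$. For two pairs with difference $(\dot u,\dot w)$, we obtain at each time

$$\begin{aligned}|F|_*&\le C\varrho^{2\alpha}\mathbf 1_Q,&\qquad|F_1-F_2|_*&\le C\varrho^{\alpha+\beta}\mathbf 1_Q\,[\dot u,\dot w]_\beta,\\ \|O\|_{L^q}&\le C_\eta,&\|O_1-O_2\|_{L^q}&\le C_\eta\,[\dot u,\dot w]_\beta .\end{aligned} \tag{16}$$

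Here $C$ does not depend on $\eta$ or $T$, and $C_\eta$ does not depend on $T$.

**Step 3: blow-up.** Map $(u,w)\in X^1_\alpha\times L^\infty$ to the pair consisting of $\mathcal R^1F(u,w)$ and the solution in (13) with source $O(u,w)$. Since $\varrho\le2\eta$ on $Q$, (16) bounds the size and the Lipschitz constant of this map by

$$C\eta^\alpha+C_\eta T^{\kappa_0}. \tag{17}$$

Choose $\eta$ small and then $T$ small. The map is then a contraction of the ball of radius $\nu$. Its fixed point $(u,w)$ solves (14), and (15) gives (3).

For $t<-T$ we have $\mathsf Hu=\mathcal Lu$, with smooth coefficients. Interior parabolic and elliptic regularity show that $u(\cdot,-T)$ is smooth. Hence $c^0=c(-T)$ is smooth and positive, and equals $\bar c$ outside $B$. By (15), $c^0\le C|x|^{-2}$ with $C$ independent of $r$. So $c^0\to\bar c$ in $L^p$ for $p<3/2$ as $B$ shrinks. This proves (a).

**Step 4: non-uniqueness.** Let $\omega=t_+^\mu$. For small $a\in\mathbb R$ we seek a solution of (14) of the form

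$$(u^a,w^a)=(u+au_0+u',\,w+w').$$

It suffices to solve

$$u'=\mathcal R^\omega\big[F(u^a,w^a)-F(u,w)\big],\qquad\mathsf Hw'=O(u^a,w^a)-O(u,w).$$

Use the norm $\|u'\|_{X_\alpha^\omega}+\sup\omega^{-1}|w'|$, with $w'=0$ for $t\le0$.

On $[-T,T]$ we have $\omega\le\min(1,\varrho^\alpha)$, because $\alpha\le2\mu$. So, for small $a$ and small $(u',w')$, the pair $(u^a,w^a)$ stays in the range of Step 2.

The estimates (16) hold at each time, and (13) involves only earlier times. With $\beta=\alpha$ they give a Lipschitz constant of the form (17) in the new norm. We may assume that $\eta$ and $T$ were chosen to make this constant at most $1/2$. With $\beta=0$, and since $[u_0,0]_0\le C\omega$, they show that the image of $(0,0)$ has norm $O(|a|)$. So there is a fixed point of norm $O(|a|)$.

The resulting solutions $c^a$ satisfy (15) and coincide for $t\le0$. Near the origin,

$$c^a-c^{a'}=(a-a')u_0+O(t_+^\mu\varrho^{\alpha-2}).$$

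By Proposition 9 they are pairwise distinct.

**Step 5: the energy identity.** Away from the singular point, each $c^a$ is a bounded weak solution and is bounded away from zero. On a shell $\{\varrho\sim\ell\}$, the rescaled Caccioppoli inequality gives $\iint|\nabla c^a|^2\le C\ell^{-1}$. By (15), it follows that $\iint|\nabla\sqrt{c_i^a}|^2\le C\ell$ on the shell. This is summable over dyadic $\ell$.

Near the origin, $c_i^a|E|^2$, $R(c^a)$ and the reaction term in (2) are all $O(\varrho^{-4})$. They are therefore integrable.

By (15) and dominated convergence, $c^a$ is continuous in time with values in $L^p$ for $p<3/2$. Since $L^{6/5}\subset(H^1)'$, the free energy $\mathcal F$ is continuous in time. For blocked species, (2) holds on either side of the singular time, and hence across it. This proves (b). ∎

## 6. Proof of Theorem 2

By (13) and a contraction argument, a bounded solution exists for a time depending only on the $L^\infty$ norm of the data. It is nonnegative, radial, and smooth for positive times. So it suffices to bound a solution that is smooth on $[0,T)$, where $T<\infty$.

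We may take $\bar V=0$. With $\gamma_i=\bar c_i$, the function $\log(c_i/\gamma_i)+z_iV$ vanishes on the boundary for Ohmic species. Hence $\mathcal F$ is nonincreasing, and the masses are bounded. The radial field therefore satisfies $|E|\le C/r^2$. Local parabolic estimates then bound $c$ on $\{r\ge r_0\}\times[0,T)$ for each $r_0>0$.

Put $Q_i=\int_0^rc_i\,r'^2dr'$. Then

$$\partial_tQ_i=D_ir^2(\partial_rc_i-z_ic_iE),\qquad\sum_iz_ic_i=\partial_rE+\frac{2E}r+A .$$

Divide the first equation by $D_ir^2$, sum over $i$, and integrate:

$$\frac d{dt}\int_0^1\sum_i\frac{Q_i}{D_ir^2}\,dr=\sum_i\big(c_i(1)-c_i(0)\big)-\frac{E(1)^2}2-\int_0^1\Big(\frac{2E^2}r+AE\Big)dr\le C-\int_0^1\frac{E^2}r\,dr .$$

Since $Q_i$ is nondecreasing in $r$, we obtain the scale-invariant bounds

$$Q_i\le Cr,\qquad|E|\le\frac Cr,\qquad\int_0^T\!\!\int_0^1\frac{E^2}r\,dr\,dt<\infty. \tag{18}$$

For $t_0\in[T/2,T)$ and small $\ell$, put

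$$c^\ell=\ell^2c(\ell r,t_0+\ell^2t),\qquad E^\ell=\ell E(\ell r,t_0+\ell^2t).$$

On $\{1/4<r<4,\ -2<t\le0\}$, (18) bounds $c^\ell$ in $L^\infty_tL^1_x$ and $E^\ell$ in $L^\infty$. On successively smaller sets, interior estimates and the Poisson equation bound $c^\ell$, then $\partial_rE^\ell$, then $\partial_rc^\ell$. They therefore also bound

$$\partial_tE^\ell=\sum_iz_iD_i(\partial_rc_i^\ell-z_ic_i^\ell E^\ell).$$

So the $E^\ell$ are uniformly Lipschitz on $[1/2,2]\times[-1,0]$. The squares of their $L^2$ norms there are at most $C\int_0^T\int_0^{2\ell}E^2r^{-1}\,dr\,dt$, which tends to zero with $\ell$ by (18). Hence $rE(r,t)\to0$ as $r\to0$, uniformly in $t<T$.

Thus $|E|\le\epsilon/r+C_\epsilon$ for every $\epsilon>0$. Test the equation for $c_i$ with $\chi^2c_i$, where $\chi$ is a cutoff equal to $1$ near the origin. For small $\epsilon$, Hardy's inequality absorbs the singular part of the drift. Gronwall's lemma gives $c\in L^\infty(0,T;L^2)$.

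Consequently $E\in L^\infty(0,T;L^6)$. Since $6>3$, De Giorgi's estimate bounds $c$ on $\Omega\times[0,T)$. ∎
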